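\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Cof}{Cof}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vinf}{V_\infty}
\newcommand{\vfin}{V_{\mathrm{fin}}}
\newcommand{\defn}[1]{\textbf{#1}}

\begin{document}

\title[Invariant measures on homogeneous spaces]{Invariant measures on homogeneous spaces\\ of Roelcke precompact groups}
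\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Roelcke precompact non-archimedean Polish group, such as the automorphism group of an $\aleph_0$-categorical structure or a countable product of symmetric groups. We prove a dichotomy for the problem of deciding which transitive $G$-spaces $G/H$ admit an invariant probability measure. If $G$ is disintegrated (in model-theoretic terms, $\omega$-stable with trivial forking), then the measure exists exactly when $H$ adds no algebraicity. For every other $G$, the set of subgroups $H$ for which the measure exists is complete analytic, so there is no Borel criterion at all. The first half extends theorems of Ackerman--Freer--Patel and Ackerman--Freer--Ne\v{s}et\v{r}il--Patel, and corrects the latter when there are infinitely many finite factors. We deduce it from a converse to Poincar\'e recurrence, which also yields ergodic measures that vanish on every orbit.
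\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Tossing a coin for each pair of natural numbers almost surely produces the Rado graph, by a procedure that treats all vertices alike. Petrov and Vershik \cite{PV} found an equally symmetric procedure for Henson's $K_n$-free graphs. Ackerman, Freer, and Patel \cite{AFP16} then proved that the isomorphism class of a countable structure carries an $S_\infty$-invariant probability measure if and only if the structure has trivial group-theoretic definable closure.

The question makes sense for any Polish group $G$. The transitive Borel $G$-spaces are the spaces $G/H$ with $H$ closed, and one asks which of them admit a $G$-invariant probability measure. Ackerman, Freer, Ne\v{s}et\v{r}il, and Patel \cite{AFNP} treated countable products of symmetric groups. Their inverse limit construction also gave $S_\infty$-invariant measures for which every isomorphism class is null.

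For $S_\infty$, that second line of work was completed in \cite{AFP17} and \cite{AFKP}, which characterize the infinitary theories having an invariant measure, respectively a properly ergodic one. For automorphism groups of other structures, much is now known about the form that invariant measures must take. Jahel and Tsankov \cite{JT} proved a general de Finetti theorem, Braunfeld, Jahel, and Marimon \cite{BJM} gave conditions under which invariance implies exchangeability, and Jahel and Joseph \cite{JJ} showed for many oligomorphic groups that ergodic actions are essentially free or essentially transitive. Crane and Towsner \cite{CT} and Ackerman \cite{Ack} obtained Aldous--Hoover representations under strong amalgamation hypotheses. In that setting Ackerman also studies existence, by comparison with $S_\infty$-invariant measures.

In general, however, the existence problems for $G$ and for $S_\infty$ differ. The Rado graph with a generic clique named has trivial definable closure. Yet a random set of vertices that is invariant under the automorphisms of the Rado graph is a mixture of i.i.d.\ sets \cite{JT}, so it is almost surely not an infinite clique.

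In this paper we determine how far the algebraicity criterion extends among Roelcke precompact non-archimedean Polish groups. This class contains all closed oligomorphic groups and all countable products of symmetric groups. Say that a closed subgroup $H\le G$ \emph{adds no algebraicity} when
\[
[U:V]=\infty\quad\text{implies}\quad [H\cap U:H\cap V]=\infty
\]
for all open subgroups $V\le U$ of $G$. This is necessary for $G/H$ to admit an invariant probability measure. Our main result, Theorem~\ref{main}, shows that it is sufficient when $G$ is \emph{disintegrated}. For automorphism groups of $\aleph_0$-categorical structures, this means that the structure is $\omega$-stable with trivial forking; examples include iterated wreath products of symmetric groups and their finite covers. The theorem also shows that for every other $G$ in the class, the subgroups $H$ for which the measure exists form a complete analytic set. Thus for the automorphism groups of the Rado graph, of $(\mathbb{Q},<)$, and of an infinite vector space over a finite field, no Borel condition on $H$ can repair the criterion.

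The positive half comes from a more general statement, Theorem~\ref{recurrence}: for disintegrated $G$, an invariant $G_\delta$ class of expansions admits an invariant probability measure as soon as it contains one recurrent point. For products of symmetric groups our criterion is not the one stated in \cite[Theorem~6.11]{AFNP}. We show by example that the ``only if'' direction of that theorem can fail when there are infinitely many finite factors.

Our construction alternates between adding witnesses and duplicating elements. This scheme is due to \cite{PV,AFP16,AFNP}; here it is carried out on a lattice of algebraically closed sets, without reference to an underlying pure set. The negative half relies on Tsankov's classification of unitary representations \cite{Tsa}, used in the manner of \cite{JT}.

\subsection{Outline of the paper}
Section~\ref{prelim} introduces disintegrated groups and recurrence, and proves the necessary conditions. Section~\ref{toy} works out the case of products of symmetric groups. Section~\ref{construction} contains the construction of invariant measures. In Section~\ref{orbits} we state the dichotomy and complete its proof, by encoding graph isomorphism in an arbitrary group that is not disintegrated. Section~\ref{conclusion} lists some questions.

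\section{Preliminaries}\label{prelim}

Throughout, $G$ is a Polish group that is \defn{non-archimedean} (its open subgroups form a basis at the identity) and \defn{Roelcke precompact} ($U\backslash G/V$ is finite for all open subgroups $U,V$). An \defn{invariant measure} is a $G$-invariant Borel probability measure. We write $G_a$ for the stabilizer of a point and $G_{(A)}$ for the pointwise stabilizer of a set.

\subsection{Algebraic closure}
Every open subgroup is a finite union of double cosets of a basic one, so there are only countably many. Let $M$ be the disjoint union of the $G$-sets $G/U$ for $U$ open; we call these the \defn{sorts}. Each open subgroup has finitely many orbits on each finite product of sorts \cite[Theorem~2.4]{Tsa}.

An \defn{element} is a point of any $G$-set whose stabilizer is open. We identify its orbit with a sort. In particular, a finite tuple of elements is an element, and $\emptyset$ denotes the empty tuple. Put
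\[
\acl(a)=\{b\in M: G_ab\text{ is finite}\}.
\]
The sets of this form are called \defn{closed}. Write $\acl(a)\vee\acl(b)=\acl(a,b)$. The following facts are standard.

\begin{lemma}\label{closed}
Let $A,B,C$ be closed sets.
\begin{itemize}
\item[(i)] $A$ meets each sort in a finite set. On each sort, $G_{(A)}$ has finitely many orbits, and those outside $A$ are infinite.
\item[(ii)] If $C\subseteq A\cap B$, then $A\cap gB=C$ for some $g\in G_{(C)}$.
\item[(iii)] $A$ has finitely many closed subsets. The closed sets form a lattice under $\cap$ and $\vee$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $A=\acl(a)$ and $B=\acl(b)$.

(i) The first assertion holds because $G_a$ has finitely many orbits on each sort. Give $M$ a relation for each $G$-orbit on each finite product of sorts. This many-sorted structure is $\aleph_0$-categorical, with automorphism group $G$. Let $F$ increase through finite $G_a$-invariant subsets of $A$ containing $a$. The partitions of a given product of sorts into $G_{(F)}$-orbits are finite and $G_a$-invariant. They are eventually constant, as there are only finitely many $G_a$-invariant equivalence relations on that product. By the Ryll-Nardzewski theorem, $M$ remains $\aleph_0$-categorical when $A$ is named, and the $G_{(A)}$-orbits on a sort are its $G_{(F)}$-orbits for large $F$. Finally, $G_{(F)}$ has finite index in $G_a$.

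(ii) Let $M_n$ be the union of the first $n$ sorts. By (i) and Neumann's lemma \cite[\S4.2]{Hod}, there is $g_n\in G_{(C)}$ with $A\cap g_nB\cap M_n=C\cap M_n$. The numbers $|A\cap gB\cap M_n|$ depend only on $G_agG_b$. Infinitely many $g_n$ lie in one such double coset, and any of these will do.

(iii) By (ii), every closed subset of $A$ has the form $A\cap gA$, so these subsets fall into finitely many $G_a$-orbits. Each of them is $\acl(c)$ for some $c\in A$, so its $G_a$-orbit is finite. Hence $A\cap B$ is the union of a finite directed family of closed sets, and is closed.
\end{proof}

A closed set $A$ is itself an element, and $\acl(A)=A$. Since $G_{(A)}$ is normal in the setwise stabilizer of $A$, each $G_{(A)}$-orbit is also an element, and by (i) this element belongs to $A$.

\subsection{Disintegrated groups}

\begin{definition}
The group $G$ is \defn{disintegrated} when it satisfies the following conditions of \emph{stationarity} and \emph{distributivity}.
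\begin{itemize}
\item[\textbf{(S)}] If $C=\acl(a)\cap\acl(b)$, and $g\in G_{(C)}$ satisfies $\acl(a)\cap\acl(gb)=C$, then $gb\in G_ab$.
\item[\textbf{(D)}] The lattice of closed sets is distributive.
\end{itemize}
\end{definition}

For the automorphism group of an $\aleph_0$-categorical structure, (S) is equivalent to $\omega$-stability. One direction is a count of types, and the other is the one-basedness of $\aleph_0$-categorical $\omega$-stable structures \cite{CHL}. Given (S), condition (D) says that forking is trivial. Our proofs do not use this translation.

A closed set $y$ \defn{covers} $C$ when it is minimal among the closed sets properly containing $C$. We will often use the following instance of (S).
\begin{equation}\label{coverS}
\parbox{0.8\textwidth}{If $y$ covers $C$ and $C\subseteq\acl(a)$, then the members of $G_{(C)}y$ that are not contained in $\acl(a)$ lie in a single $G_a$-orbit.}
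\end{equation}

\subsection{Unitary representations}
In a continuous unitary representation of $G$, let $P_A$ be the orthogonal projection onto the $G_{(A)}$-fixed vectors. Recall that $P_Af$ lies in the closed convex hull of $G_{(A)}f$, and that $P_Agf=P_Af$ for $g\in G_{(A)}$. The next lemma and its proof are taken from \cite[Proposition~3.2]{JT}.

\begin{lemma}\label{projections}
For all closed sets $A,B$, we have $P_AP_B=P_{A\cap B}$.
\end{lemma}

\begin{proof}
By \cite[Theorem~4.2]{Tsa}, every continuous unitary representation of $G$ embeds in a direct sum of copies of $\ell^2(M)$. On $\ell^2(M)$, the projection $P_A$ is multiplication by the indicator of $A$, by Lemma~\ref{closed}(i).
\end{proof}

\subsection{Recurrence and transitive $G$-spaces}
Let $\Omega$ be a countable $G$-set with open stabilizers, so that $G$ acts continuously on $2^\Omega$. The spaces of expansions of $M$ by countably many relations are of this form. For $x\in2^\Omega$ write $x^g=x\circ g=g^{-1}\cdot x$, so that $(x^g)^h=x^{gh}$.

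\begin{definition}
A point $x\in 2^\Omega$ is \defn{recurrent} when, for every neighborhood $K$ of $x$ and all elements $a$ and $b\notin\acl(a)$, the set $\{gb: g\in G_a,\ x^g\in K\}$ is infinite.
\end{definition}

The following form of Poincar\'e recurrence adapts the necessity argument of \cite{AFP16}.

\begin{lemma}\label{poincare}
For any invariant measure on $2^\Omega$, almost every point is recurrent.
\end{lemma}

\begin{proof}
Fix $a$, $b\notin\acl(a)$, and a clopen set $K$, and put $R(y)=\{gb:g\in G_a,\ y^g\in K\}$. The map $R$ is $G_a$-equivariant. If $R(y)$ were finite and non-empty with positive probability, then averaging the uniform measures on these sets would give a non-zero finite $G_a$-invariant measure on the countably infinite orbit $G_ab$. So $R(y)$ is almost surely empty or infinite, and it contains $b$ when $y\in K$. There are countably many triples $(a,b,K)$.
\end{proof}

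A closed subgroup $H\le G$ \defn{adds no algebraicity} when $H_ab$ is infinite whenever $G_ab$ is. This restates the definition in the introduction. Let $G$ act on $M\times M$ through the first coordinate only, and define $x_H\in 2^{M\times M}$ by setting $x_H(a,a')=1$ if and only if $a\in Ha'$.

\begin{lemma}\label{embedding}
The orbit of $x_H$ is a $G_\delta$ set equivariantly homeomorphic to $G/H$. Its points are recurrent if and only if $H$ adds no algebraicity. In particular, if $G/H$ admits an invariant measure, then $H$ adds no algebraicity.
\end{lemma}

\begin{proof}
The group $H$ fixes $x_H$, and $(g\cdot x_H)(c,c)=1$ if and only if $g\in G_cH$. The sets $G_cH/H$ form a neighborhood basis of $H$ in $G/H$, so $gH\mapsto g\cdot x_H$ is a topological embedding. Its image is Polish, hence $G_\delta$.

Recurrence is preserved by $G$. If $H$ adds no algebraicity, then $H_a$ witnesses the recurrence of $x_H$. Conversely, let $c=(a,b)$. If $g\in G_a$ and $x_H^g(c,c)=1$, then $gb\in H_ab$. So recurrence makes $H_ab$ infinite for $b\notin\acl(a)$. The last assertion follows from Lemma~\ref{poincare}.
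\end{proof}

\section{Toy case: products of symmetric groups}\label{toy}

In this section, $G$ is the product of the symmetric groups on the blocks of a partition of a countable set. Let $\vinf$ and $\vfin$ be the unions of the infinite and of the finite blocks, and let $N$ be the factor of $G$ that acts on $\vinf$.

\begin{proposition}\label{products}
The group $G$ is disintegrated, and its closed sets correspond to the finite subsets of $\vinf$. A closed subgroup $H$ adds no algebraicity if and only if
\begin{equation}\label{corrected}
\text{for all finite $F\subseteq\vinf$, every orbit of $H_{(F)}$ on $\vinf\setminus F$ is infinite.}
\end{equation}
\end{proposition}

\begin{proof}
For finite $F,F'\subseteq\vinf$, the groups $N_{(F)}$ and $N_{(F')}$ generate $N_{(F\cap F')}$. So for each element $a$ there is a least finite set $F_a$ with $N_{(F_a)}\le G_a$. The group $G_a$ preserves $F_a$ and contains an open subgroup of the compact factor, so it is commensurable with $G_{(F_a)}$. Hence $b\in\acl(a)$ if and only if $F_b\subseteq F_a$, and $G_{(\acl(a))}=N_{(F_a)}$. This gives (D). Commensurability also shows that $H_ab$ is finite exactly when each point of $F_b$ has a finite $H_{(F_a)}$-orbit, which gives the last assertion.

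In the situation of (S), $g\in N$ fixes $F_a\cap F_b$ pointwise and $F_a\cap gF_b=F_a\cap F_b$. Some $u\in N_{(F_a)}$ then agrees with $g$ on $F_b$, and $ub=gb$.
\end{proof}

By Theorem~\ref{main} below, $G/H$ therefore admits an invariant measure if and only if \eqref{corrected} holds. The condition in \cite[Theorem~6.11]{AFNP}, almost-trivial definable closure, asks instead that $H_{(F\cup\vfin)}$ fix no point of $\vinf\setminus F$. The two agree when $\vfin$ is finite. In general the latter condition is not necessary.

\begin{example}
Take one infinite block $\vinf$, and one block of size $2^n$ for each $n\in\N$. Identify $\vfin$ with the binary tree, so that the blocks are its levels. Assign to the points of $\vinf$ independent uniformly random branches, recording this by the relation ``$t$ lies on the branch of $v$''. Then apply a Haar-random element of $\prod_nS_{2^n}$ to the resulting structure. Its law is $G$-invariant.

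Almost surely the chosen branches are distinct and dense. Any two countable dense sets of branches are matched by an automorphism of the tree. Indeed, density allows a back-and-forth construction of a bijection that preserves the levels at which branches separate, and such a bijection induces an automorphism. So the measure is concentrated on a single $G$-orbit. But an automorphism of the structure that fixes $\vfin$ pointwise is the identity, so the definable closure of $\vfin$ is the whole structure.
\end{example}

The step that fails is in the proof of \cite[Proposition~6.12]{AFNP}, where a point definable from a tuple together with $\vfin$ is taken to be the only realization of its type over the tuple.

\section{Weighted limit construction}\label{construction}

In this section $G$ is disintegrated, $X\subseteq2^\Omega$ is an invariant $G_\delta$ set, and $x\in X$ is recurrent. We build an invariant measure on $X$ as a limit of weighted averages of translates $x^g$.

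\subsection{Setup}
Let $J$ be the set of join-irreducible closed sets, that is, those $j$ having a unique maximal proper closed subset $j^-$. We call $j^-$ the \defn{base} of $j$. For an element $a$, let $J(a)$ be the finite set of $j\in J$ contained in $\acl(a)$. Then $\acl(a)$ is the join of $J(a)$, and (D) gives
\[
J(a,b)=J(a)\cup J(b).
\]
The \defn{height} of $j$ is $|J(j)|$, and its \defn{family} is $[j]=G_{(j^-)}j$. The families partition $J$, members of a family have the same base and height, and $g[j]=[gj]$. Each $G$-orbit in $J$ contains finitely many families with a given base.

A \defn{weight} is a finitely supported function $w\colon J\to[0,1]$ whose sum over each family is at most $1$. (For $G=S_\infty$, it is a finitely supported subprobability measure on $\N$.) Put
\[
w[a]=\prod_{j\in J(a)}w(j),\qquad w[b/a]=\prod_{j\in J(b)\setminus J(a)}w(j).
\]
In each sort, only finitely many $a$ have $w[a]>0$. Enumerate the $G$-orbits in $J$, and let $J_n$ be the union of the first $n$ of them. We call $w$ \defn{$n$-fine} when $w\le1/n$ everywhere and $w$ sums to $1$ over each family $[j]\subseteq J_n$ with $w[j^-]>0$.

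When $G_b\le G_a$ and $g\in G$, we say that $gb$ \defn{lies over} $ga$. A \defn{test} is a tuple $(a,b,K,\eta)$, where $G_b\le G_a$, the set $K\subseteq2^\Omega$ is clopen and $G_b$-invariant, and $\eta>0$. Whether $x^g\in K$ depends only on $gb$; if it holds, we call $gb$ a \defn{witness}. For $a'\in Ga$, let $\rho_w(a')$ be the sum of $w[b'/a']$ over all witnesses $b'$ lying over $a'$. The \defn{score} of $w$ on the test is
\[
\Phi_w=\sum\bigl\{w[a']: a'\in Ga,\ \rho_w(a')\ge\eta\bigr\}.
\]
The first lemma is the only place where recurrence is used.

\begin{lemma}[Duplication]\label{duplication}
Given a weight $w$, finitely many tests, and $n\ge1$, there is an $n$-fine weight whose score on each test is at least that of $w$.
\end{lemma}

\begin{proof}
Increasing a weight pointwise lowers no score. We describe a second operation, \emph{splitting} a member $j$ of the support of $w$, with the same property.

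Let $E$ be the join of the support, and let $D$ be the join of those $k\in J(E)$ that do not contain $j$. By (D), $J(D)$ consists of exactly these $k$. Thus $j^-\subseteq D$ and $j\not\subseteq D$. Choose $d$ with $\acl(d)=D$ such that $G_d$ fixes each member of $J(D)$, the family $[j]$, and each point of $D\cap Ga$ for every test $(a,b,K,\eta)$. This is possible because these are finitely many elements of $D$.

By recurrence there is $h\in G_d$ with $hj\notin J(E)$ and with $x^h$ as close to $x$ as we like. As $E\cap Gb$ is finite, we can arrange that for every test, $h$ takes each witness in $E$ to a witness. If $k\supseteq j$, then $hk\supseteq hj$, so $hk\notin J(E)$. Define
\[
w'(j)=w'(hj)=\tfrac12w(j),\qquad w'(hk)=w(k)\quad\text{for $k\in J(E)$ with $k\supsetneq j$},
\]
and let $w'=w$ elsewhere. The sum over $[j]$ is unchanged. For $k\supsetneq j$, the base of $hk$ contains $hj$, so $[hk]$ misses $J(E)$, and its $w'$-sum is the $w$-sum of $[k]$. Hence $w'$ is a weight.

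For $c\in D$ we have $w'[c]=w[c]$. For $c\in E\setminus D$ we have $hc\notin E$ and $w'[c]=w'[hc]=w[c]/2$. Suppose that $a'$ contributes a positive term to a score of $w$. Then $a'$ lies in $E$, as do all witnesses $b'$ that contribute to $\rho_w(a')$.
\begin{itemize}
\item If $a'\in D$, then $ha'=a'$. Each such $b'\in D$ contributes as before. Each such $b'\notin D$ gives two witnesses $b',hb'$ over $a'$, each contributing half as much. So $\rho_{w'}(a')\ge\rho_w(a')$.
\item If $a'\notin D$, then $w'[b'/a']=w'[hb'/ha']=w[b'/a']$. So both $a'$ and $ha'$ contribute $w[a']/2$ to the new score.
\end{itemize}
Thus splitting lowers no score.

Now treat the finitely many heights $t$ occurring in $J_n$ or in the support, in increasing order. First increase the weight so that it sums to $1$ on each of the finitely many families $[j]\subseteq J_n$ of height $t$ with $w[j^-]>0$. Then split members of height $t$ until all have weight at most $1/n$. Among the members of height at most $t$, splitting $j$ affects only $j$ and $hj$. So this process ends, and it does not disturb the heights already treated.
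\end{proof}

The next lemma is the only place in this section where (S) is used.

\begin{lemma}[Counting]\label{counting}
Suppose $G_b\le G_a$. There is a constant $m(b/a)>0$ such that
\[
\sum_{b'\text{ over }a'}w[b'/a']\le m(b/a)
\]
for every weight $w$ and every $a'\in Ga$ with $w[a']>0$. As $n\to\infty$, the sum tends to $m(b/a)$ uniformly over $n$-fine $w$ and such $a'$.
\end{lemma}

\begin{proof}
If $\acl(b)=\acl(a)$, then the sum equals $[G_a:G_b]$.

Next suppose that $b=(a,j)$, where $j\in J\setminus J(a)$, the base of $j$ is contained in $\acl(a)$, and $G_a$ fixes $[j]$. By \eqref{coverS}, $G_aj=[j]\setminus J(a)$. For $a'=ga$, the sum is therefore the sum of $w$ over $[gj]\setminus J(a')$. This is at most $1$, and it is at least $1-|J(a)|/n$ if $w$ is $n$-fine and $j\in J_n$. So $m(b/a)=1$ works.

If the lemma holds for $b$ over $a$ and for $c$ over $b$, then it holds for $c$ over $a$, with the product of the constants. In the general case, list $J(b)\setminus J(a)$ as $j_1,\dots,j_r$ in order of height. Starting with $a$, adjoin in turn the elements $[j_1],j_1,\dots,[j_r],j_r,b$, and call the resulting tuple $c$. Each step is of one of the two kinds above, so the lemma holds for $c$ over $a$. Since $G_c\le G_b$ and $\acl(c)=\acl(b)$, it holds for $b$ with $m(b/a)=m(c/a)/[G_b:G_c]$.
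\end{proof}

Write $m(a)=m(a/\emptyset)$. By Lemma~\ref{duplication} there are arbitrarily fine weights, and since $m(a)>0$, a fine enough weight has $w[a']>0$ for some $a'\in Ga$. So the constants are determined as limits. It follows that $m(ga)=m(a)$ and $m(b)=m(b/a)\,m(a)$. For a $G_a$-invariant clopen set $K$, define
\[
\nu_w^a(K)=\frac1{m(a)}\sum\bigl\{w[a']: a'=ga\text{ for some $g$ with }x^g\in K\bigr\}.
\]
This is $1/m(a)$ times the score on the test $(a,a,K,1)$. It is finitely additive in $K$, and for $u\in G$ we have
\begin{equation}\label{invariance}
\nu_w^{ua}(u\cdot K)=\nu_w^a(K).
\end{equation}
By Lemma~\ref{counting}, as $w$ becomes fine,
\begin{equation}\label{coherence}
\nu_w^a(2^\Omega)\to1\qquad\text{and}\qquad\nu_w^b(K)-\nu_w^a(K)\to0\quad\text{whenever }G_b\le G_a.
\end{equation}

The last preparatory lemma says that witnesses of mass $\eta$ are found, with high probability, in a bounded number of trials.

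\begin{lemma}[Sampling]\label{sampling}
Given a test $(a,b,K_0,\eta)$ and $\varepsilon>0$, there are an element $c$ and a $G_c$-invariant clopen set $K\subseteq G_a\cdot K_0$ such that every weight $w$ satisfies
\[
\nu_w^c(2^\Omega\setminus K)\le\varepsilon+1-\Phi_w/m(a).
\]
\end{lemma}

\begin{proof}
Choose $\ell\ge1$ with $\exp(-\ell\eta/m(b/a))\le\varepsilon$. Let $c_1,\dots,c_r$ represent the $G_a$-orbits on $(G_ab)^\ell$, and put $c=(c_1,\dots,c_r)$. Let $K$ be the union of the sets $u\cdot K_0$, where $u\in G_a$ and $ub$ is an entry of some $c_s$. This is a finite union, and it is $G_c$-invariant.

Fix $w$, and $a'\in Ga$ with $w[a']>0$. For $e\in\{b,c,c_1,\dots,c_r\}$, define a measure on the points $e'$ of $Ge$ lying over $a'$ by
\[
p_e(e')=w[e'/a']/m(e/a).
\]
By Lemma~\ref{counting}, it has mass at most $1$, and the image of $p_c$ under the projection to $Gc_s$ is at most $p_{c_s}$.

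The domains of $p_{c_1},\dots,p_{c_r}$ partition the domain of $p_b^{\otimes\ell}$. Call $s$ \emph{separated} when the sets $J(b_i)\setminus J(a)$ are pairwise disjoint, where $c_s=(b_1,\dots,b_\ell)$. Put $t_s=m(c_s/a)/m(b/a)^\ell$. On the domain of $p_{c_s}$, the measure $p_b^{\otimes\ell}$ equals $t_sp_{c_s}$ if $s$ is separated, and is at most $(\max w)\,t_sp_{c_s}$ otherwise. Applying this to finer and finer weights shows that the constants $t_s$, for separated $s$, sum to $1$.

Let $f(a')=p_c\{gc: ga=a',\ x^g\notin K\}$. If $x^g\notin K$, then no entry of any $gc_s$ is a witness. So for each $s$, the number $f(a')$ is at most the $p_{c_s}$-measure of the set of tuples containing no witness. Averaging over separated $s$ with coefficients $t_s$ gives
\[
f(a')\le p_b^{\otimes\ell}\{\text{tuples containing no witness}\}\le\bigl(1-\rho_w(a')/m(b/a)\bigr)^\ell.
\]
Thus $f(a')\le\varepsilon$ when $\rho_w(a')\ge\eta$, and $f(a')\le1$ always. The lemma follows, because $\nu^c_w(2^\Omega\setminus K)=\sum_{a'}f(a')\,w[a']/m(a)$ and $\sum_{a'}w[a']\le m(a)$.
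\end{proof}

\subsection{Construction}
We first express $X$ as an intersection of open sets with open stabilizers. Write $X=\bigcap_kQ_k$ with each $Q_k$ open, and consider the countably many open sets $G_ag\cdot Q_k$. Each contains $X$. If $y$ lies in all of them, then each open set $\{g:y^g\in Q_k\}$ is dense in $G$. By the Baire category theorem, $y^g\in X$ for some $g$, and so $y\in X$. List these sets as $O_1,O_2,\dots$, each occurring infinitely often.

Let $w_0=0$. At Stage $n\ge1$ we choose an $n$-fine weight $w_n$, an element $c_n$, and a $G_{c_n}$-invariant clopen set $K_n\subseteq O_n$, so that
\begin{equation}\label{inductive}
\nu_{w_n}^{c_k}(K_k)>1-1/k\qquad\text{for }1\le k\le n.
\end{equation}
Put $\varepsilon=1/(3n)$, and fix $a$ such that $O_n$ is $G_a$-invariant.

\medskip\noindent
\underline{Stage $n.0$:} Adding mass.

By Lemma~\ref{duplication} and \eqref{coherence}, there is a weight $w$ that satisfies the inequalities \eqref{inductive} for $k<n$ and has $\nu_w^a(2^\Omega)>1-\varepsilon$.

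\medskip\noindent
\underline{Stage $n.1$:} Adding witnesses.

Let $g_1a,\dots,g_ra$ be the distinct points $a'\in Ga$ with $w[a']>0$. Each $x^{g_i}$ lies in $X\subseteq O_n$, so some clopen $K_0\subseteq O_n$ contains them all. Choose $b$ such that $G_b\le G_a$ and $K_0$ is $G_b$-invariant. Let $v$ be a weight that is positive on $\bigcup_iJ(g_ib)$, and put $w'=(1-\theta)w+\theta v$.

The quantities $\nu_{w'}^{c_k}(K_k)$ and $w'[g_ia]$ are polynomials in $\theta$. So for small $\theta>0$ the earlier inequalities persist, and $\sum_iw'[g_ia]>(1-\varepsilon)m(a)$. Let $\eta=\min_iw'[g_ib/g_ia]$, which is positive. Then $w'$ scores more than $(1-\varepsilon)m(a)$ on the test $(a,b,K_0,\eta)$.

\medskip\noindent
\underline{Stage $n.2$:} Duplication.

Apply Lemma~\ref{sampling} to this test and $\varepsilon$, obtaining $c_n$ and $K_n\subseteq G_a\cdot K_0\subseteq O_n$. Apply Lemma~\ref{duplication} to $w'$, using this test and the tests $(c_k,c_k,K_k,1)$ for $k<n$. We obtain an $n$-fine weight $w_n$, which we take so fine that $\nu_{w_n}^{c_n}(2^\Omega)>1-\varepsilon$. Then $\nu_{w_n}^{c_n}(K_n)>1-3\varepsilon$, so \eqref{inductive} holds.

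\medskip\noindent
\underline{Stage $\infty$:} The limiting measure.

Fix a non-principal ultrafilter $\mathcal U$ on $\N$. For a clopen set $K$, choose $a$ such that $K$ is $G_a$-invariant, and put $\mu(K)=\lim_{n\to\mathcal U}\nu^a_{w_n}(K)$. By \eqref{coherence}, this does not depend on $a$ and is a finitely additive probability measure on the clopen sets. By compactness, it extends uniquely to a Borel probability measure on $2^\Omega$.

\subsection{Invariant measures from recurrent points}

\begin{theorem}\label{recurrence}
Let $G$ be disintegrated. An invariant $G_\delta$ set $X\subseteq2^\Omega$ admits an invariant measure if and only if it contains a recurrent point.
\end{theorem}

\begin{proof}
Necessity is Lemma~\ref{poincare}. Given a recurrent point, the measure $\mu$ above is invariant by \eqref{invariance}. By \eqref{inductive}, $\mu(O_k)\ge\mu(K_k)\ge1-1/k$. Each set $O_k$ is listed infinitely often, so it has measure $1$. Hence $\mu(X)=1$.
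\end{proof}

We also obtain a counterpart of \cite[Theorem~4.4]{AFNP} for all disintegrated groups. Its hypothesis plays the role of splitting of types in \cite{AFNP} and of rootedness in \cite{AFKP}. Suppose that $\Omega$ contains $Ga\times\N$, with $G$ acting trivially on $\N$. Each $y\in2^\Omega$ then gives each $a'\in Ga$ a \defn{label} $y(a',\cdot)\in2^\N$, which might for instance record a quantifier-free type.

\begin{corollary}
Let $G$ be disintegrated, and let $X\subseteq2^\Omega$ be an invariant $G_\delta$ set. Suppose that some recurrent point of $X$ gives distinct labels to $a',a''\in Ga$ whenever $\acl(a')\cap\acl(a'')=\acl(\emptyset)$. Then $X$ admits an ergodic invariant measure for which every orbit is null.
\end{corollary}

\begin{proof}
The condition on labels defines an invariant $G_\delta$ set $X'\subseteq X$. By Theorem~\ref{recurrence} and ergodic decomposition, $X'$ admits an ergodic invariant measure. Suppose that the orbit of some $y\in X'$ has positive measure. By Lemma~\ref{embedding}, its stabilizer $H$ adds no algebraicity, so all $H$-orbits on $J$ are infinite. Neumann's lemma gives $h\in H$ with $J(a)\cap J(ha)=\emptyset$. Then $\acl(a)\cap\acl(ha)=\acl(\emptyset)$, although $y$ gives $a$ and $ha$ the same label.
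\end{proof}

\section{$G$-orbits admitting invariant measures}\label{orbits}

Let $\Sub(G)$ be the standard Borel space of closed subgroups of $G$, whose Borel sets are generated by the conditions $H\cap gG_a\ne\emptyset$. Let $\Cof(G)$ be the set of those $H$ for which $G/H$ admits an invariant measure. We can now state the main result.

\begin{theorem}\label{main}
Let $G$ be a Roelcke precompact non-archimedean Polish group.
\begin{itemize}
\item[(a)] If $G$ is disintegrated, then $H\in\Cof(G)$ if and only if $H$ adds no algebraicity.
\item[(b)] If $G$ is not disintegrated, then $\Cof(G)$ is a complete analytic subset of $\Sub(G)$. In particular it is not Borel, and some closed subgroup that adds no algebraicity lies outside it.
\end{itemize}
\end{theorem}

Part (a) follows from Lemma~\ref{embedding} and Theorem~\ref{recurrence}.

For (b), the map $H\mapsto x_H$ is Borel, so the relation $y\in G\cdot x_H$ is analytic. By \cite[Theorem~29.26]{Kec}, the condition $\mu(G\cdot x_H)=1$ is analytic in $(H,\mu)$. Hence $\Cof(G)$ is analytic. The subgroups that add no algebraicity form a Borel set containing $\Cof(G)$, so the last assertion of (b) follows from the first.

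Isomorphism of graphs on $\N$ is a complete analytic set of pairs \cite{FS}. It therefore suffices to give a Borel map $(\Gamma_0,\Gamma_1)\mapsto H$ such that $H\in\Cof(G)$ if and only if $\Gamma_0\cong\Gamma_1$. We define the map in Lemma~\ref{generic} and prove the two directions in Propositions~\ref{forward} and \ref{backward}. For the rest of the section, $G$ is not disintegrated.

The idea is as follows. The failure of (S) or (D) provides two kinds of pairs that cannot be told apart by invariant random labels on their coordinates. We build an orbit in which the labels on pairs of one kind can encode $\Gamma_0$, while those on pairs of the other kind encode only $\Gamma_1$ or a one-vertex graph.

\subsection{Patterns}
We first find the two kinds of pairs. When (S) holds, they come from a projective space. The presence of such a space is familiar from geometric stability theory \cite{CHL}; we give a direct proof.

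\begin{lemma}\label{geometry}
Suppose that \textup{(S)} holds and \textup{(D)} fails. Then there are a closed set $C$ and a set $L$ of covers of $C$ with the following properties. The set $L$ is a finite union of $G_{(C)}$-orbits. With lines $\{z\in L:z\subseteq x\vee y\}$, it is the projective space of an infinite-dimensional vector space over a finite field $\mathbb F_q$.
\end{lemma}

\begin{proof}
We first show that the lattice is modular. Let $A'\subseteq A$ and $B$ be closed, and put $D=A'\vee(A\cap B)$. By Lemma~\ref{closed}(ii), some $g\in G_{(D)}$ satisfies $A\cap(A'\vee gB)=D$. Then
\[
A\cap gB=D\cap gB=g(D\cap B)=A\cap B.
\]
By (S), applied to the elements $(A,A',D)$ and $B$, we have $gB=uB$ for some $u$ that preserves $A$, $A'$, and $D$. Applying $u^{-1}$ gives $A\cap(A'\vee B)=D$, as required.

A modular non-distributive lattice has distinct members $A_1,A_2,A_3$ with a common pairwise meet $C$ and a common pairwise join. Let $x\subseteq A_1$ cover $C$, and put $y=(x\vee A_3)\cap A_2$ and $z=(x\vee y)\cap A_3$. By the dimension formula in modular lattices of finite length, $x,y,z$ are distinct covers of $C$, and $z\subseteq x\vee y$.

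By modularity, the covers of $C$ form a projective space in which lines are allowed to have two points. Such a space is a disjoint union of irreducible subspaces, two points lying in the same one exactly when their line has a third point; see \cite{Bir,FF}. Let $\Pi$ be the irreducible subspace containing $x,y,z$, and let $Y=G_{(C)}y$, an infinite set. By \eqref{coverS}, applied with $a=(C,x)$, we have $Y\subseteq\Pi$.

Let $L\subseteq\Pi$ be the union of the lines joining two points of $Y$. Lines are finite, and $G_{(C)}$ has finitely many orbits on $Y^2$, so it has finitely many on $L$. We claim:
\begin{itemize}
\item[($*$)] If $z'\in L$ and $y'\in Y\setminus\{z'\}$, then the line $z'y'$ contains two points of $Y$.
\end{itemize}
Given $z'$, this holds for some $y'$ by the definition of $L$. So it holds for all $y'$ by \eqref{coverS}, applied with $a=(C,Y,z')$.

Now let $z_3$ lie on the line through distinct points $z_1,z_2\in L$, and choose $y_0\in Y$ off this line. By ($*$) there are $y_i\in Y\setminus\{y_0\}$ on the lines $z_iy_0$, for $i=1,2$. The coplanar lines $y_1y_2$ and $z_3y_0$ meet in a point of $L$ other than $y_0$. By ($*$) again, $z_3y_0$ contains two points of $Y$, so $z_3\in L$.

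Thus $L$ is an infinite subspace of $\Pi$. Its finitely generated subspaces are finite, by Lemma~\ref{closed}(iii). The theorems of Veblen--Young and Wedderburn finish the proof.
\end{proof}

We now define a $G$-set $\Delta$, which is a finite union of infinite sorts, and an invariant compact set of functions $r\colon\Delta^2\to\{0,1\}$, called \defn{patterns}. We also define a \defn{random pattern} with invariant law. For a closed set $A$, ``on $A$'' will mean on the finite set $\Delta\cap A$. Note that $\Delta\cap\acl(\emptyset)$ is empty.

\medskip\noindent
\textbf{Case I:} (S) fails.

Fix $a,b,C$ and $g_0\in G_{(C)}$ witnessing the failure. Neither $a$ nor $b$ lies in $C$, so both have infinite orbits. Let $\Delta=Ga\cup Gb$. There is just one pattern, given by $r(x,y)=0$ if and only if $(x,y)\in G(a,b)$. Thus $r(a,b)=0$ and $r(a,g_0b)=1$.

\medskip\noindent
\textbf{Case II:} (S) holds and (D) fails.

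Take $C$ and $L$ from Lemma~\ref{geometry}, and call the translates $gL$ \defn{geometries}. Let $\Delta$ be their disjoint union, that is, the set of pairs $(L',z)$ with $L'$ a geometry and $z\in L'$. The closure of such a pair is $z$. So a closed set meets finitely many geometries, each in a finite subspace.

A pattern is obtained by choosing a bilinear form on the vector space of each geometry, and setting $r(x,y)=0$ exactly when $x,y$ lie in the same geometry and its form vanishes on $(x,y)$. For the random pattern, choose the forms independently from Haar measure. Each $g\in G$ maps geometries to geometries by collineations. These are induced by semilinear bijections \cite{FF}, which transport bilinear forms and preserve Haar measure. This gives the required invariance.

\begin{lemma}\label{patterns}
The following hold in both cases.
\begin{itemize}
\item[(i)] If $A,B$ are closed and patterns $r_1,r_2$ agree on $A\cap B$, then some pattern agrees with $r_1$ on $A$ and with $r_2$ on $B$.
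\item[(ii)] Let $A\subseteq B$ be closed, and let $g_1,g_2,\ldots\in G_{(A)}$ satisfy $g_iB\cap\bigvee_{k<i}g_kB=A$ for $i>1$. Let $r'$ be a pattern and $r$ the random pattern. Almost surely, if $r=r'$ on $A$, then $r^{g_i}=r'$ on $B$ for infinitely many $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Only Case II needs an argument. Two bilinear forms with the same zeros are proportional, and forms on two subspaces that coincide on the intersection have a common extension. Rescaling and extending in each geometry gives (i).

For (ii), condition on the forms on $\bigvee_{k<i}g_kB$. The forms on $g_iB$ are then uniformly distributed among the extensions of the forms on $A$. The number $Q$ of such extensions is finite and independent of $i$. If $r=r'$ on $A$, then by rescaling at least one extension gives $r^{g_i}=r'$ on $B$. So each trial succeeds with conditional probability at least $1/Q$.
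\end{proof}

\subsection{Generic configurations}
Fix graphs $\Gamma_0,\Gamma_1$ on $\N$.

\begin{definition}
Let $S\subseteq\Delta$, and let $r$ be the restriction of a pattern to $S$. A \defn{decoration} of $S$ consists of
\begin{itemize}
\item an equivalence relation on $S$, whose set of classes is denoted $I$;
\item four binary relations $E_x,E'_x,F_x,F'_x$ on $I$, for each $x\in S$;
\item a set of \defn{active} pairs $(x,y)\in S^2$, each with a function $\lambda_{xy}\colon I\to\N$.
\end{itemize}
For each active pair $(x,y)$ we require that
\begin{align*}
(i,i')\in E_x\cap E'_y&\ \Longrightarrow\ \lambda_{xy}(i)=\lambda_{xy}(i'),\\
(i,i')\in F_x\cap F'_y&\ \Longrightarrow\ \lambda_{xy}(i)\text{ and }\lambda_{xy}(i')\text{ are adjacent in }\Gamma_{r(x,y)}.
\end{align*}
A \defn{configuration} on $S$ is such an $r$ together with a decoration.
\end{definition}

Configurations are structures on $S$ in a countable relational language. They restrict to subsets, and a finite set carries countably many. As before, $\sigma^g$ denotes the pullback of $\sigma$ along $g$.

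Fix a pattern. Decorations of finite sets $S_1,S_2$ that agree on $S_1\cap S_2$ have a common extension to any finite $S\supseteq S_1\cup S_2$, as follows. Take the equivalence relation generated by the two given ones. Take the unions of the relations, of the sets of active pairs, and of the functions $\lambda_{xy}$, extending the latter by $0$. This restricts correctly to $S_1$ and $S_2$, since a class meeting both sets meets their intersection.

To check the requirements, let $(x,y)$ be active in $S_1$, say, and let $(i,i')\in E_x\cap E'_y$. If $i,i'$ both meet $S_1$, then all these data are present in $S_1$. Otherwise both relations come from $S_2$, so $x,y\in S_2$ and all the data are present in $S_2$. The same applies to $F_x\cap F'_y$. Together with Lemma~\ref{patterns}(i), this proves:
\begin{equation}\label{amalgam}
\parbox{0.8\textwidth}{Configurations on closed sets $A,B$ that agree on $A\cap B$ have a common extension to any closed set containing $A\cup B$.}
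\end{equation}

Call a configuration $\sigma$ on $\Delta$ \defn{generic} when, for all closed $A\subseteq B$ and every configuration $\tau$ on $B$ that agrees with $\sigma$ on $A$, there is $g\in G_{(A)}$ with $\sigma^g=\tau$ on $B$.

\begin{lemma}\label{generic}
The generic configurations form a single $G$-orbit $\cO$. There is a Borel map $(\Gamma_0,\Gamma_1)\mapsto H$ such that $H$ is the stabilizer of a point of $\cO$.
\end{lemma}

\begin{proof}
Build $\sigma$ on an increasing sequence of closed sets exhausting $M$, treating the countably many triples $(A,B,\tau)$ in turn. Using \eqref{amalgam}, first extend $\sigma$ to a closed set $D\supseteq A$. If $\tau$ agrees with $\sigma$ on $A$, choose $g\in G_{(A)}$ with $gB\cap D=A$, and amalgamate $\sigma$ with the translate of $\tau$ to $gB$. The union is generic.

Whether given data on a finite set form a configuration depends on finitely many edges of $\Gamma_0$ and $\Gamma_1$. So if all choices are made least possible in fixed enumerations, then $\sigma$ is a Borel function of the graphs.

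Genericity is preserved by $G$. The usual back-and-forth argument along closed sets now shows that if two generic configurations agree on a closed set $A$, then an element of $G_{(A)}$ takes one to the other. For $A=\acl(\emptyset)$, this gives a single orbit. It also shows that the stabilizer $H$ of $\sigma$ meets $gG_a$ if and only if $\sigma^{g'}=\sigma$ on $\acl(a)$ for some $g'\in gG_a$. This is a Borel condition on $\sigma$, as such $g'$ have only finitely many restrictions to $\Delta\cap\acl(a)$.
\end{proof}

Thus $H\in\Cof(G)$ if and only if $\cO$ admits an invariant measure.

Given a configuration on $\Delta$ and $x,y\in\Delta$, let $\Gamma_{xy}$ be the following directed graph, with loops allowed. Its vertices are the classes of the equivalence relation on $I$ generated by $E_x\cap E'_y$. Its edge relation is the image of $F_x\cap F'_y$. The definition does not mention $r$, the active pairs, or the functions $\lambda_{xy}$.

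\begin{lemma}\label{decode}
In a generic configuration, the following hold.
\begin{itemize}
\item[(i)] The set $I$ is infinite. Each class in $I$ contains points $z,z'$ with $\acl(z)\cap\acl(z')=\acl(\emptyset)$.
\item[(ii)] If $(x,y)$ is active, then $\Gamma_{xy}\cong\Gamma_{r(x,y)}$. Otherwise $\Gamma_{xy}$ has one vertex.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A$ be closed and $z'\in\Delta\setminus A$. Any extension of the decoration on $A$ to the point $z'$, with no new active pair, extends to a configuration on $A\vee\acl(z')$. By genericity, it is realized by a point of $G_{(A)}z'$.

Placing $z'$ in a new class shows that $I$ is infinite. Given $z$, take $A=\acl(z)$, choose $z'$ with $A\cap\acl(z')=\acl(\emptyset)$, and place it in the class of $z$. This proves (i).

For (ii), let $A$ contain $x,y$ and representatives of classes $i,i'$, and place $z'$ in a new class $i''$. Adding pairs that involve $i''$ only to $E_x,E'_y,F_x,F'_y$ affects no requirement other than that of $(x,y)$. If $(x,y)$ is not active, we may add $(i,i'')$ and $(i',i'')$ to $E_x\cap E'_y$. So $\Gamma_{xy}$ has one vertex.

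If $(x,y)$ is active, then $\lambda_{xy}(i'')$ may be given any value, so $\lambda_{xy}$ is onto. When $\lambda_{xy}(i)=\lambda_{xy}(i')$, we may give $i''$ this value and join it to both as above. So the vertices of $\Gamma_{xy}$ are exactly the fibers of $\lambda_{xy}$. Finally, we may give $i''$ any value adjacent to $\lambda_{xy}(i)$ and add $(i,i'')$ to $F_x\cap F'_y$. Hence $\lambda_{xy}$ induces an isomorphism onto $\Gamma_{r(x,y)}$.
\end{proof}

\subsection{Non-existence of invariant measures}
The relations attached to a point live on the set $I$, which $G$ moves. To turn them into labels in a fixed space, we enumerate $I$ at random.

\begin{lemma}\label{enumerate}
Let $\mu$ be an invariant measure on $\cO$. There is a random pair $(\sigma,e)$ with $G$-invariant law such that $\sigma$ has law $\mu$ and $e\colon\N\to I(\sigma)$ is a bijection.
\end{lemma}

\begin{proof}
Give $\widetilde\cO=\{(\sigma,i):\sigma\in\cO,\ i\in I(\sigma)\}$ the $\sigma$-finite measure obtained by integrating counting measure on $I(\sigma)$ against $\mu$. The action of $G$ preserves it. For $z\in\Delta$, let $f_z\in L^2(\widetilde\cO)$ be the indicator of $z\in i$. The products of the $f_z$ with indicators of cylinder sets in $\cO$ have open stabilizers and span a dense subspace. So the representation on $L^2(\widetilde\cO)$ is continuous.

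Let $P=P_{\acl(\emptyset)}$. By Lemma~\ref{closed}(i) there are finitely many distinct vectors $Pf_z$. They are non-negative and are permuted by $G$. Let $\varphi$ be their sum, and let $Z=\{\varphi=0\}$, which is invariant up to null sets. If $\acl(z)\cap\acl(z')=\acl(\emptyset)$, then Lemma~\ref{projections} gives
\[
\langle 1_Zf_z,f_{z'}\rangle=\langle 1_Zf_z,P_{\acl(z)}P_{\acl(z')}f_{z'}\rangle=\langle1_Zf_z,Pf_{z'}\rangle=0.
\]
By Lemma~\ref{decode}(i), the supports of these products $f_zf_{z'}$ cover $\widetilde\cO$. Hence $Z$ is null.

For almost every $\sigma$, then, $\varphi(\sigma,\cdot)^2$ is a positive summable function on the infinite set $I(\sigma)$. Sample classes independently with probabilities proportional to it, and let $e$ list them in order of first appearance. Almost surely $e$ is a bijection. The joint law is invariant because $\mu$ and $\varphi$ are.
\end{proof}

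\begin{proposition}\label{forward}
If $\Gamma_0\not\cong\Gamma_1$, then $\cO$ admits no invariant measure.
\end{proposition}

\begin{proof}
Suppose that it admits one, and take $(\sigma,e)$ from Lemma~\ref{enumerate}. Let $r$ be the pattern of $\sigma$. For $x\in\Delta$, let the label $\xi_x\in(2^{\N\times\N})^4$ be the pullback of $(E_x,E'_x,F_x,F'_x)$ along $e$. The joint law of $r$ and $(\xi_x)_{x\in\Delta}$ is invariant, with $G$ acting on the indices.

The pair $(\xi_x,\xi_y)$ determines a copy of $\Gamma_{xy}$ in a Borel way. Let $W$ be the Borel set of pairs of labels for which this graph is isomorphic to $\Gamma_0$. By Lemma~\ref{decode}(ii),
\begin{equation}\label{W}
(\xi_x,\xi_y)\in W\quad\Longleftrightarrow\quad(x,y)\text{ is active and }r(x,y)=0.
\end{equation}
Every configuration on a closed set occurs with positive probability, because by genericity countably many translates of that event cover $\cO$. So the event in \eqref{W} has positive probability whenever some pattern vanishes at $(x,y)$.

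\medskip\noindent
\textbf{Case I.} Let $f,f'$ be bounded real Borel functions of a label. Apply Lemma~\ref{projections} in $L^2$ of the law of $(\xi_x)_{x\in\Delta}$. It gives
\[
\EE\bigl[f(\xi_a)f'(\xi_b)\bigr]=\bigl\langle f(\xi_a),P_Cf'(\xi_b)\bigr\rangle,
\]
and likewise for $g_0b$ in place of $b$. The right-hand sides agree, since $g_0\in G_{(C)}$. So $(\xi_a,\xi_b)$ and $(\xi_a,\xi_{g_0b})$ have the same law. But the first lies in $W$ with positive probability, and the second never does.

\medskip\noindent
\textbf{Case II.} Write the vector space of $L$ as an increasing union of finite subspaces $V_n$. Let $\beta$ be a form defining $r$ on $L$, and let $d_n$ be its rank on $V_n$. The configuration on $C$ does not constrain this form, and $G_{(C)}$ preserves $L$. So genericity over $C$ makes $\beta$ non-degenerate on subspaces of arbitrarily large dimension. Hence $d_n\to\infty$.

We use a standard character sum estimate. If $\chi$ is a non-trivial additive character of $\mathbb F_q$ and $\psi,\psi'\colon V_n\to[-1,1]$, then by Cauchy--Schwarz,
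\[
\bigl|\EE_{u,v\in V_n}\psi(u)\psi'(v)\chi(\beta(u,v))\bigr|^2\le\PP_{v,v'\in V_n}\bigl(\beta(\cdot,v-v')=0\text{ on }V_n\bigr)=q^{-d_n}.
\]
Moreover $1_{\beta=0}-1/q=q^{-1}\sum_{\chi\ne1}\chi\circ\beta$. Let $x_n,y_n$ be independent uniform points of the projective space of $V_n$, independent of $(\sigma,e)$. The zero vector has negligible mass, so dominated convergence gives
\[
\EE\bigl[(1_{r(x_n,y_n)=0}-1/q)\,f(\xi_{x_n})f'(\xi_{y_n})\bigr]\to0
\]
for all bounded real Borel $f,f'$.

The pairs in $L^2$ lie in finitely many $G$-orbits. Choose representatives $(a_s,b_s)\in L^2$. Along a subsequence, the probability that $(x_n,y_n)$ lies in the $s$th orbit tends to some $\alpha_s$, with $\sum_s\alpha_s=1$. By invariance,
\[
\sum_s\alpha_s\,\PP\bigl(r(a_s,b_s)=0,\ (\xi_{a_s},\xi_{b_s})\in T\bigr)=\frac1q\sum_s\alpha_s\,\PP\bigl((\xi_{a_s},\xi_{b_s})\in T\bigr)
\]
for every Borel rectangle $T$, and hence for every Borel set $T$. Take $T=W$. By \eqref{W} the two sums are equal. They are positive, because the zero forms define a pattern. This is a contradiction.
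\end{proof}

\subsection{Constructing the invariant measure}

\begin{proposition}\label{backward}
If $\Gamma_0\cong\Gamma_1$, then $\cO$ admits an invariant measure.
\end{proposition}

\begin{proof}
Compose each $\lambda_{xy}$ having $r(x,y)=1$ with a fixed isomorphism $\Gamma_1\to\Gamma_0$. This is an equivariant Borel bijection onto the configurations for $(\Gamma_0,\Gamma_0)$, and it preserves genericity. So we may assume that $\Gamma_0=\Gamma_1$.

The definition of a decoration then does not involve the pattern. We have seen that the finite decorations form a strong amalgamation class, so their Fra\"iss\'e limit has trivial definable closure. By \cite[Theorem~1.1]{AFP16}, or Theorem~\ref{main}(a) for $S_\infty$, there is a $\Sym(\Delta)$-invariant random decoration $\delta$ of $\Delta$ that is almost surely isomorphic to this limit.

Let $S\subseteq S'$ be finite subsets of $\Delta$, and let $\delta'$ be a decoration of $S'$. Let $g_1,g_2,\ldots$ be permutations that fix $S$ pointwise, such that the sets $g_iS'$ pairwise meet only in $S$. We claim that almost surely, if $\delta=\delta'$ on $S$, then $\delta^{g_i}=\delta'$ on $S'$ for some $i$.

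For a permutation $g$ fixing $S$ pointwise, let $\chi_g$ be the indicator of the event that $\delta^g=\delta'$ on $S'$. There are countably many such indicators. All have the same projection $\varphi\ge0$ onto the $\Sym(\Delta)_{(S)}$-fixed vectors. By Lemma~\ref{projections} and Proposition~\ref{products}, applied to $\Sym(\Delta)$, the vectors $\chi_{g_i}-\varphi$ are pairwise orthogonal. So the averages of the $\chi_{g_i}$ tend to $\varphi$ in $L^2$, and almost surely on $\{\varphi>0\}$ some $\chi_{g_i}$ equals $1$. Almost surely on $\{\varphi=0\}$, every $\chi_g$ vanishes. By the extension property of the Fra\"iss\'e limit, $\delta$ and $\delta'$ then differ on $S$. This proves the claim.

Let $r$ be the random pattern, independent of $\delta$. The configuration $\sigma=(r,\delta)$ has $G$-invariant law. Fix closed sets $A\subseteq B$ and a configuration $\tau=(r',\delta')$ on $B$. Using Lemma~\ref{closed}(ii), choose $g_i\in G_{(A)}$ as in Lemma~\ref{patterns}(ii). Almost surely, if $r=r'$ on $A$, then $r^{g_i}=r'$ on $B$ for infinitely many $i$. Condition on $r$ and apply the claim to these $g_i$. It follows that almost surely, if $\sigma=\tau$ on $A$, then $\sigma^{g_i}=\tau$ on $B$ for some $i$. There are countably many triples $(A,B,\tau)$, so $\sigma$ is almost surely generic.
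\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Concluding remarks}\label{conclusion}

For a Roelcke precompact non-archimedean Polish group $G$, our results show that four conditions are equivalent:
\begin{itemize}
\item $G$ is disintegrated;
\item every invariant $G_\delta$ subset of a space $2^\Omega$ that has a recurrent point admits an invariant measure;
\item the algebraicity criterion describes $\Cof(G)$;
\item $\Cof(G)$ is Borel.
\end{itemize}

\subsection{Open questions}
The subgroups built in Section~\ref{orbits} have infinitely many orbits on $\Delta^3$. Theorem~\ref{main}(b) therefore leaves room for a simpler description of the Roelcke precompact members of $\Cof(G)$. Is there one when $G$ is the automorphism group of the Rado graph, or of an infinite vector space over a finite field?

We have not treated groups that are not Roelcke precompact. The algebraicity criterion also holds for countable discrete groups, where it says that $H$ has finite index; compare \cite[Corollary~6.6]{AFNP}. Which non-archimedean Polish groups satisfy it?

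\end{document}
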